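\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\sU}{\mathscr U}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\jac}{\mathfrak j}
\newcommand{\col}[1]{\langle #1\rangle}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
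\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Mixing solutions to the two-fluid Euler equations\\ for curved interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct turbulent Rayleigh--Taylor mixing from curved interfaces for the inhomogeneous incompressible Euler equations, in every dimension and for every density ratio. Two fluids at rest, separated by a smooth closed connected hypersurface, have infinitely many admissible mixing solutions unless they form the stable flat equilibrium. The mixing zone opens quadratically in time, and no admissible solution mixes at a faster order. The solutions can be chosen to satisfy the local energy inequality. The same construction applies to curved vortex sheets, where the growth is linear.
\end{abstract}

\tableofcontents

\section{Introduction}

The Saffman--Taylor, Kelvin--Helmholtz and Rayleigh--Taylor instabilities all replace a sharp interface by a growing zone of mixed fluid. Convex integration has produced weak solutions with this behaviour in each of the three cases, at first for a flat interface, where the averaged motion is one-dimensional. The passage to curved interfaces was made in \cite{CCF,FS} for the first instability, and in \cite{MS} for the second one in the plane. For the Rayleigh--Taylor instability it has, to our knowledge, remained open. This paper carries it out.

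\subsection{Two fluids and their interface}

Let $n\geq2$, and let $\Omega$ be a smooth bounded domain in $\R^n$ or a periodic channel $\T^{n-1}\times(-H,H)$. We study
\begin{align}\begin{split}\label{eq:euler}
\pa_t\theta+\divv(\theta v)=0,\qquad \divv v&=0,\\
\pa_t(\rho v)+\divv(\rho v\otimes v)+\nabla p&=-g\rho e_n,
\end{split}\end{align}
with $g>0$ and $v$ tangent to $\pa\Omega$. Here $\theta\in\{0,1\}$ marks the heavy fluid, and
\[
\rho=\rho_-+[\rho]\theta,\qquad [\rho]:=\rho_+-\rho_-,\qquad 0<\rho_-\leq\rho_+.
\]
Initially a smooth, compact, connected hypersurface $\Gamma\subset\Omega$ without boundary divides $\Omega$ into two domains $\Omega_\pm$, and $\theta_0$ is the indicator function of $\Omega_+$. The unit normal $\nu$ of $\Gamma$ points into $\Omega_+$. We consider two kinds of initial velocity, and attach to each an exponent $\gamma$.
\begin{description}
\item[(RT), $\gamma=2$.] The fluids are at rest, $v_0=0$, and $\rho_+>\rho_-$.
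\item[(KH), $\gamma=1$.] The field $v_0$ is divergence-free in $\Omega$ and tangent to $\pa\Omega$. It is smooth and curl-free on each $\overline{\Omega}_\pm$, and its jump across $\Gamma$ does not vanish identically.
\end{description}

\subsection{The macroscopic fan}

Our starting point is the treatment of the porous media equation by Castro, Faraco and Gebhard \cite{CFG}. They close the averaged equations by letting the potential energy fall as fast as possible. This yields a conservation law whose entropy solution is a rarefaction fan. Along a curved interface they keep the profile of the fan fixed and take the positions of its level sets as unknowns, after scaling out its thickness and subtracting the leading motion of the interface.

We transfer this description to \eqref{eq:euler}. The set on which the heavy fluid has volume fraction $\lambda\in[0,1]$ will be the normal graph
\[
\big\{\,y+t^\gamma\big(f(t,y)+c(y)Z(\lambda)\big)\nu(y):y\in\Gamma\,\big\}.
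\]
The profile $Z$ comes from maximal release of potential energy, the opening rate $c$ is prescribed, and $f$ has to be found.

Inertia causes two new difficulties. First, the density no longer determines the velocity, so momentum has to be balanced across the fan. Second, fluids at rest along a curved interface immediately begin to slide past each other. The energy of this shear inside the fan has the same order, $t^4$, as the potential energy released by mixing. It has to be kept in the leading order balance, and it is what allows the fan to open along stably stratified parts of $\Gamma$.

\subsection{Results and outline of the proof}

Theorem \ref{thm:main} gives mixing solutions under an explicit algebraic condition on the opening rate. By Corollary \ref{cor:main} this condition can be met for all the data above, except for the stable flat equilibrium. In particular, graphs of arbitrary slope, overhanging interfaces, bubbles and drops are covered. Theorem \ref{thm:upper} shows that the order $t^\gamma$ is optimal among all admissible weak solutions.

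In Section \ref{sec:level} we join the fan to two exact potential flows and integrate the conservation laws across the level sets. Four equations on $\Gamma$ remain. In \cite{CFG} the corresponding equation is solved by a Cauchy--Kovalevskaya theorem, for analytic interfaces. Here it is enough to solve the equations to infinite order at $t=0$, which can be done for smooth interfaces. In Section \ref{sec:construction} we do so, remove the remainder by an explicit correction inside the fan, and compute the dissipation. Section \ref{sec:proofs} completes the proofs. Appendix \ref{sec:CI} contains the convex integration argument.

\subsection{On the local energy inequality}

The fan draws energy from an unstable pressure gradient and from shear. If one of these sources is present at every point of $\Gamma$, our solutions are bounded and satisfy the local energy inequality. Otherwise energy has to be carried along the interface. We then obtain bounded solutions with decreasing total energy, and also locally dissipative solutions with $|v|\leq C/t$. In that case we do not obtain boundedness and local dissipation together.

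\subsection{Open questions}

The construction is local in time and assumes that the two phases are initially irrotational. It would be interesting to treat rough interfaces and interfaces that meet $\pa\Omega$. We also do not know the best constant in Theorem \ref{thm:upper} when shear is present.

\section{Ill-posedness and subsolutions}\label{sec:relaxation}

This section fixes the notions of solution, reviews earlier work and explains the choice of $Z$.

\subsection{The sharp interface problem}

If the interface is required to stay sharp, \eqref{eq:euler} is locally solvable for analytic data \cite{SSBF,SS}, but it is ill-posed in classes of finite regularity \cite{Ebin,KL}. Analytic vortex sheets in a homogeneous fluid are also limits of thin layers foliated by sheets \cite{EFM2,EFM3}. For data that are merely smooth we turn to weak solutions.

\begin{definition}\label{def:solution}
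A pair $\theta\in L^\infty((0,T)\times\Omega;\{0,1\})$, $v\in L^\infty(0,T;L^2(\Omega))$ is a \emph{solution} if
\begin{gather*}
\iint v\cdot\nabla\varphi=0,\qquad \iint\theta(\pa_t\varphi+v\cdot\nabla\varphi)+\int\theta_0\varphi(0)=0,\\
\iint\big(\rho v\cdot(\pa_tW+v\cdot\nabla W)-g\rho W_n\big)+\int\rho_0v_0\cdot W(0)=0
\end{gather*}
for all $\varphi,W\in C_c^\infty([0,T)\times\overline\Omega)$ with $W$ divergence-free and tangent to $\pa\Omega$. Put $\cE:=\frac12\rho|v|^2+g\rho x_n$. The solution is \emph{admissible} if $\int\cE(t)\leq\int\cE_0$ for almost every $t$. It is \emph{locally dissipative} if $v\in L^3$, it has a bounded pressure $p$, and
\begin{equation}\label{eq:balance}
\pa_t\cE+\divv\big((\cE+p)v\big)=-d
\end{equation}
holds with some $d\geq0$, with initial value $\cE_0$ and with no flux through $\pa\Omega$.
\end{definition}

\subsection{The Euler system as a differential inclusion}

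Consider states $w=(\theta,j_+,j_-,S,q)$, where $j_\pm$ and $q$ are vectors and $S$ is a symmetric matrix. We abbreviate $\theta_+=\theta$, $\theta_-=1-\theta$ and $u=\rho_+j_++\rho_-j_-$. The \emph{pure states} are
\begin{align*}
w_+(v,p)&:=\big(1,\,v,\,0,\,\rho_+v\otimes v,\,(\tfrac12\rho_+|v|^2+p)v\big),\\
w_-(v,p)&:=\big(0,\,0,\,v,\,\rho_-v\otimes v,\,(\tfrac12\rho_-|v|^2+p)v\big).
\end{align*}
Let $K(p,M):=\{w_\pm(v,p):|v|\leq M\}$. For pure states, \eqref{eq:euler} and \eqref{eq:balance} are equivalent to the linear system
\begin{align}\begin{split}\label{eq:linear}
\pa_t\theta_\pm+\divv j_\pm&=0,\\
\pa_tu+\divv S+\nabla p+g\rho e_n&=0,\\
\tfrac12\pa_t\tr S+\divv q+gu_n&=-d.
\end{split}\end{align}

\begin{definition}
Let $\sU\subset(0,T)\times\Omega$ be open, let $p$ be bounded and continuous, and let $M(t)>0$ be continuous on $(0,T)$. A continuous distributional solution $\bar w$ of \eqref{eq:linear} on $(0,T)\times\Omega$ is a \emph{subsolution with mixing zone} $\sU$ if $\bar w(t,x)$ lies in the interior of $\conv K(p(t,x),M(t))$ on $\sU$, and is a pure state with pressure $p(t,x)$ elsewhere.
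\end{definition}

The next theorem belongs to the framework of De Lellis and Sz\'ekelyhidi \cite{DS}. The inclusion of the energy flux, also for variable density, is due to Gebhard and Kolumb\'an \cite{GKeuler,GKlocal}. We prove the version stated here in Appendix \ref{sec:CI}.

\begin{theorem}\label{thm:CI}
Let $\bar w$ be a subsolution, let $\varphi\in L^\infty(\Omega)$, and let $\delta(t)>0$ be continuous on $(0,T)$. There are infinitely many solutions $w$ of \eqref{eq:linear}, with the same $p$ and $d$, which equal $\bar w$ outside $\sU$ and lie in $K(p,M)$ almost everywhere in $\sU$. A sequence of them converges to $\bar w$ weakly in $L^2_{\rm loc}$. Moreover,
\begin{enumerate}[(a)]
\item $0<\int_B\theta(t)<|B|$ for every $t$ and every ball $B$ with $\{t\}\times B\subset\sU$,
\item $|\int(\theta-\bar\theta)(t)\varphi|\leq\delta(t)$ for every $t$,
\item $\int(\frac12\tr S+g\rho x_n)\,dx$ is the same for $w$ and $\bar w$ at almost every time.
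\end{enumerate}
\end{theorem}

Here $\theta(t)$ is the weakly continuous representative. We will use the following sufficient condition for lying inside the hull.

\begin{lemma}\label{lem:hull}
For every $L>1$ there is $C=C(L,n,\rho_\pm)$ with the following property. Suppose that $0<\theta<1$, $|v_\pm|<M$, $0<\mu<M^2$, $\mu\Id<R<L\mu\Id$ and $|q'|<M\mu$. Then
\begin{equation}\label{eq:state}
\theta_+w_+(v_+,p)+\theta_-w_-(v_-,p)+(0,0,0,R,q')
\end{equation}
lies in the interior of $\conv K(p,CM)$.
\end{lemma}

\begin{proof}
The quantities $(\theta,v_\pm,R,q')$ are coordinates on $\{0<\theta<1\}$, and the hypotheses are open conditions. It is therefore enough to show membership in the hull. Suppose that $\theta\geq\frac12$; the other case is symmetric. We replace $v_+$ by $v_++Y$, where $Y$ is a random vector of mean zero. The average of the resulting pure states is \eqref{eq:state} provided
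\[
\rho_+\theta\,\mathbb E[Y\otimes Y]=R,\qquad
\tfrac12\rho_+\theta\,\mathbb E[|Y|^2Y]=q'':=q'-Rv_+-\tfrac12(\tr R)v_+ .
\]
Write $q''=|q''|e$ with $|e|=1$, and note that $|q''|\leq CM\mu$. Let $Y$ equal $Y_1$ or $Y_2$, each with probability $\frac12$.

We take $Y_1$ of mean zero with the two values $b_1e$ and $-b_2e$. Its second and third moments along $e$ are $b_1b_2$ and $b_1b_2(b_1-b_2)$. Choose $b_1,b_2>0$ with $b_1b_2=2\mu/(\rho_+\theta)$ and $b_1-b_2=2|q''|/\mu$. We take $Y_2$ uniformly distributed on the $2n$ points $\pm\sqrt{n\mu_i}\,\xi_i$, where $(\mu_i,\xi_i)$ are orthonormal eigenpairs of $2(R-\mu e\otimes e)/(\rho_+\theta)$. Then both identities hold and $|Y|\leq CM$.
\end{proof}

\subsection{Known subsolutions}

Subsolutions for the flat vortex sheet and the flat Muskat interface were found by Sz\'ekelyhidi \cite{Sz1,Sz2}. Curved Muskat interfaces were treated in \cite{CCF,FS}, and bubbles and turned interfaces in \cite{CFM2}; see \cite{LM} for a jump in viscosity. Mengual and Sz\'ekelyhidi \cite{MS} obtained admissible solutions for closed vortex sheets in a homogeneous planar fluid. These constructions need only finitely many derivatives of the interface. From \cite{FS,MS} we take the observation that a strict subsolution requires its evolution equation to hold only approximately near $t=0$.

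For the Rayleigh--Taylor problem, Gebhard, Kolumb\'an and Sz\'ekelyhidi \cite{GKS} constructed admissible mixing solutions for large density ratios. The Boussinesq approximation and its selection principles are studied in \cite{GKbou,GHK,KO}. The work closest to ours is \cite{GKlocal}, which gives locally dissipative solutions of \eqref{eq:euler}, also outside the range of densities of \cite{GKS}. As far as we know, all these constructions start from the flat interface and use one-dimensional subsolutions.

\subsection{Choice of the profile}\label{sec:profile}

Consider a one-dimensional mixture with volume fraction $\theta(z)$, in which the two fluids have vertical volume fluxes $j$ and $-j$. Its kinetic energy is at least
\[
\int\frac{j^2}{2m(\theta)}\,dz,\qquad m(\theta):=\frac{\theta(1-\theta)}{\rho_+(1-\theta)+\rho_-\theta},
\]
and it releases potential energy at the rate $-g[\rho]\int j\,dz$. For given kinetic energy, the Cauchy--Schwarz inequality shows that the release is fastest when $j$ is a negative multiple of $m(\theta)$. After a change of time, the criterion of \cite{CFG} thus leads to $\pa_\tau\theta-\pa_zm(\theta)=0$. The entropy solution of the unstable Riemann problem has the level sets $z=\tau Z(\theta)$, where
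\[
Z:=-m',\qquad Z'(\lambda)=\frac{2\rho_+\rho_-}{(\rho_+(1-\lambda)+\rho_-\lambda)^3}>0.
\]
This profile is not new; compare \cite{Otto,KMW,GKlocal}. We record that $Z(0)=-1/\rho_+$, $Z(1)=1/\rho_-$ and $\int_0^1Z=0$, and we introduce the positive constants
\begin{gather*}
I:=\int_0^1mZ'\,d\lambda=\int_0^1Z^2\,d\lambda=\frac1{3\rho_+\rho_-},\qquad J_1:=\int_0^1\lambda(1-\lambda)Z'\,d\lambda,\\
J_2:=\frac12\int_0^1\lambda(1-\lambda)\Big(\frac{1-\lambda}{\rho_+}+\frac\lambda{\rho_-}\Big)Z'\,d\lambda .
\end{gather*}

\section{The main result}\label{sec:main}

In case (KH) put $A:=v_0$. In case (RT) let $A$ be the initial acceleration
\[
A:=-\rho_0^{-1}\nabla p_0-ge_n,
\]
where $p_0\in H^1(\Omega)$ is determined up to a constant by requiring $A$ to be divergence-free and tangent to $\pa\Omega$. By elliptic regularity for transmission problems, $p_0$ is smooth on each $\overline\Omega_\pm$.

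In both cases the traces $A_\pm$ on $\Gamma$ have a common normal component $A\cdot\nu$. We define the \emph{slip} $s$ and the \emph{Rayleigh--Taylor coefficient} $a$ by
\[
s:=A_+-A_-,\qquad a:=\pi_+-\pi_-,\qquad
\pi_\pm:=\begin{cases}-\pa_\nu p_0|_{\Omega_\pm}&\text{in case (RT)},\\ 0&\text{in case (KH)}.\end{cases}
\]
Borrowing a term used for the Muskat problem, we call $y\in\Gamma$ \emph{fully stable} if $s(y)=0$ and $a(y)\leq0$.

For a smooth function $c>0$ and a smooth tangent field $\sigma$ on $\Gamma$, set
\begin{equation}\label{eq:D}
D:=\gamma Ic^2a+(2\gamma-1)J_1c\,s\cdot\sigma-(3\gamma-2)\Big(\tfrac12\gamma^2Ic^3+J_2c|\sigma|^2+\gamma Ic^2|\sigma|\Big).
\end{equation}
The field $\sigma$ describes the exchange of tangential momentum between the fluids, and $t^{3\gamma-3}D$ will be the leading dissipation per unit area.

\begin{theorem}\label{thm:main}
Suppose that $\int_\Gamma D>0$, and let $\varepsilon>0$. There are $T>0$, a function $f\in C^\infty([0,T]\times\Gamma)$ with $f(0)=A\cdot\nu/\gamma$, and infinitely many admissible solutions $(\theta,v)$ on $(0,T)$ with the following properties. Write
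\begin{equation}\label{eq:X}
X_t(y,\lambda):=y+h(t,y,\lambda)\nu(y),\qquad h:=t^\gamma\big(f(t,y)+c(y)Z(\lambda)\big),
\end{equation}
and $\sU_t:=X_t(\Gamma\times(0,1))$.
\begin{enumerate}[(i)]
\item Outside $\sU_t$ the fluids are unmixed, and all the solutions coincide with one smooth irrotational flow. They share a bounded pressure, which is continuous for $t>0$, and $|v|\leq Ct^{\gamma-1}$.
\item For every $t\in(0,T)$ and every ball $B\subset\sU_t$ one has $0<\int_B\theta(t)<|B|$.
\item Along a sequence of these solutions, $\theta$ converges weakly to a continuous function $\bar\theta$ with $\bar\theta(t,X_t(y,\lambda))=\lambda+O(t^N)$ for every $N$.
\item The balance \eqref{eq:balance} holds with a function $d$ supported in the mixing zone, and
\[
\Big|t^{3-3\gamma}\int_\Omega d(t,x)\,dx-\int_\Gamma D\Big|\leq\varepsilon .
\]
If $D>0$ on $\Gamma$, then $d\geq0$, so the solutions are locally dissipative.
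\end{enumerate}
Without pointwise positivity of $D$, all of this holds with $d\geq0$ if the velocity bound in (i) is replaced by $|v|\leq C/t$.
\end{theorem}

\begin{corollary}\label{cor:main}
In case (RT), if $\Gamma$ is horizontal with the heavy fluid below, then the state of rest is the only admissible solution. For all other data (RT), and for all data (KH), there are $c$ and $\sigma$ with $\int_\Gamma D>0$. If $\Gamma$ has no fully stable point, they can be chosen with $D>0$.
\end{corollary}

\begin{theorem}\label{thm:upper}
There is a constant $C$, depending only on the data, such that every admissible solution satisfies, for almost every $t$,
\[
\|\theta(t)-\theta_0\|_{L^1}\leq Ct^\gamma,\qquad \|v(t)-t^{\gamma-1}A\|_{L^2}^2\leq Ct^{3\gamma-2}.
\]
\end{theorem}

\begin{remark}
a) In case (RT) with $\sigma=0$ we have $D=2Ic^2(a-4c)$. If $a>0$ on $\Gamma$, every opening rate $0<c<a/4$ therefore occurs. The edges of the mixing zone lie at normal distances
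\[
\Big(\frac{A\cdot\nu}2-\frac c{\rho_+}\Big)t^2+O(t^3),\qquad \Big(\frac{A\cdot\nu}2+\frac c{\rho_-}\Big)t^2+O(t^3).
\]
Within this family the dissipation is largest for $c=a/6$. For the flat unstable interface $a=g[\rho]$.

b) The first bound of Theorem \ref{thm:upper} is attained up to the constant. Indeed, $\|\theta-\theta_0\|_{L^1}=\int(\theta-\theta_0)(1-2\theta_0)$ is affine in $\theta$, and for $\bar\theta$ it is at least $\int\bar\theta(1-\bar\theta)\geq t^\gamma/C$. It suffices to use Theorem \ref{thm:CI}(b) with $\varphi=1-2\theta_0$ and $\delta(t)=t^3$.

c) In case (KH) the densities may be equal. Then $\theta$ is a passive marker, and we obtain solutions of the homogeneous Euler equations for curved vortex sheets in every dimension.
\end{remark}

\section{Level set formulation}\label{sec:level}

\subsection{Coordinates and orders}

Near $\Gamma$ write $x=y+z\nu(y)$, and extend functions on $\Gamma$ constantly in $z$. Put $\Xi:=\Id+z\nabla_\Gamma\nu$ on $T_y\Gamma$ and $\jac:=\det\Xi$, so that $dx=\jac\,dy\,dz$. The component of a vector $Y$ orthogonal to $\nu$ is denoted by $Y^\tau$.

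Since $\pa_\lambda h=t^\gamma cZ'>0$, formula \eqref{eq:X} defines coordinates $(y,\lambda)$ on $\overline{\sU_t}$ for small $t>0$. We call this set the \emph{fan}. Its \emph{edges} are $\{\lambda=0\}$ and $\{\lambda=1\}$, and its \emph{core} is $\{\frac14\leq\lambda\leq\frac34\}$. We write $\lambda_+=\lambda$ and $\lambda_-=1-\lambda$. The symbol $\sum$ denotes summation over the two signs.

A function on the fan is $O_k$ if it equals $t^k$ times a smooth function of $(t,y,\lambda)\in[0,T]\times\Gamma\times[0,1]$. It is \emph{negligible} if it is $O_k$ for every $k$. Derivatives of $h$ are taken in the variables $(t,y,\lambda)$, and all other derivatives are Eulerian. The formulas
\[
\pa_z\lambda=\frac1{t^\gamma cZ'},\qquad \pa_t\lambda=-\frac{\pa_th}{t^\gamma cZ'},\qquad (\nabla\lambda)^\tau=-\frac{\Xi^{-1}\nabla_\Gamma h}{t^\gamma cZ'}
\]
show that $\pa_z$ lowers the order by $\gamma$, that $\pa_t$ lowers it by one, and that tangential derivatives preserve it.

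\subsection{Integration across the fan}

Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,\frac14]$ and $\chi=1$ on $[\frac34,1]$. For a function $Y$ on the fan let
\[
\col Y:=\int_{h(t,y,0)}^{h(t,y,1)}Y\jac\,dz,\qquad
\cI Y:=\frac1\jac\Big(\int_{h(t,y,0)}^zY\jac\,dz'-\chi(\lambda)\col Y\Big),
\]
and put $\beta:=\jac^{-1}\pa_z(\chi(\lambda))$. Vectors are integrated componentwise. Both operations raise the order by $\gamma$, and $\cI Y$ vanishes on the edges. The function $\beta=O_{-\gamma}$ is nonnegative, is supported in the core, and has $\col\beta=1$. Since $\divv(Y\nu)=\jac^{-1}\pa_z(\jac Y)$,
\begin{equation}\label{eq:I}
\divv\big((\cI Y)\nu\big)=Y-\col Y\beta .
\end{equation}
If $Y=O_k$ vanishes on both edges, then
\begin{equation}\label{eq:columns}
\col{\pa_tY}=\pa_t\col Y,\qquad \col{\divv Y}=O_{k+\gamma}.
\end{equation}
Indeed, the normal part of the divergence integrates to zero.

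We use the convention $(\divv S)_i=\pa_jS_{ij}$. For a tangential field $G$, the relation $\nabla\nu=\Xi^{-1}\pa_z\Xi$ on $T_y\Gamma$ gives
\begin{equation}\label{eq:shear}
\divv(G\otimes\nu+\nu\otimes G)=\Xi^{-1}\jac^{-1}\pa_z(\jac\,\Xi G)+(\divv G)\nu .
\end{equation}
Finally, for a tangent field $Y$ on $\Gamma$ put $\cT Y:=\beta\,(\Xi Y+(Y\cdot\nabla_\Gamma h)\nu)$. This is the Piola transform of $(\chi'(\lambda)Y,0)$ under $X_t$. Hence it is supported in the core, and
\begin{equation}\label{eq:piola}
\divv\cT Y=\beta\divv_\Gamma Y .
\end{equation}

\subsection{The ansatz}

The unknowns are smooth functions $f,\psi_+,\psi_-$ and a smooth tangent field $\sigma_+$ on $[0,T]\times\Gamma$.

\emph{The outer flows.} Write $A=H_\pm+\nabla\Phi^0_\pm$ on $\Omega_\pm$. In case (RT) we take $H_\pm=0$ and $\Phi_\pm^0=-p_0/\rho_\pm-gx_n$. In case (KH), $H_\pm$ is the curl-free and divergence-free field on a slight enlargement of $\Omega_\pm$ across $\Gamma$ which is tangent to the boundary and has the same circulations as $v_0$. It exists by Hodge theory.

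Let $\Omega_\pm(t)$ be the two domains on either side of the fan. Let $\Phi_\pm$ be harmonic in $\Omega_\pm(t)$, with value $\psi_\pm$ on the adjacent edge and with zero normal derivative on $\pa\Omega$. Then
\begin{equation}\label{eq:outer}
v=t^{\gamma-1}(H_\pm+\nabla\Phi_\pm),\qquad p=-\rho_\pm\big(\pa_t(t^{\gamma-1}\Phi_\pm)+\tfrac12|v|^2+gx_n\big)
\end{equation}
is an exact Euler flow in $\Omega_\pm(t)$, smooth up to $t=0$. Let $B_\pm(t,y)$ and $P_\pm(t,y)$ be the values of $H_\pm+\nabla\Phi_\pm$ and of $p$ on the edge.

\emph{Mass.} In the fan we start from
\[
v_+^0:=t^{\gamma-1}\Big(B_+-\frac{\lambda_-\sigma_+}{\rho_+}\Big),\qquad v_-^0:=t^{\gamma-1}\Big(B_-+\frac{\lambda_+\sigma}{\rho_-}\Big).
\]
We set $r_\pm:=\pa_t\lambda_\pm+\divv(\lambda_\pm v_\pm^0)$ and
\[
j_\pm:=\lambda_\pm v_\pm^0-(\cI r_\pm)\nu,\qquad v_\pm:=j_\pm/\lambda_\pm .
\]
Since $r_\pm=O_{-1}$ and $\cI r_\pm$ vanishes on the edges, we have $v_\pm=O_{\gamma-1}$.

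\emph{Momentum.} Fix a small $\kappa>0$, put $k:=(|\sigma|^2+\kappa^2)^{1/2}$, and define
\[
\hat R:=\frac{\gamma c}k(\sigma-k\nu)\otimes(\sigma-k\nu)+\kappa\Id,\qquad R^0:=t^{2\gamma-2}m(\lambda)\hat R .
\]
Then
\begin{equation}\label{eq:Rhat}
\hat R\geq\kappa\Id,\qquad(\hat R\nu)^\tau=-\gamma c\sigma,\qquad \tr\hat R=2\gamma c|\sigma|+O(\kappa).
\end{equation}
For a pressure $p$ and a symmetric stress $R$, the error in the momentum equation is
\[
\cM(p,R):=\sum\rho_\pm\big(\pa_tj_\pm+\divv(v_\pm\otimes j_\pm)+g\lambda_\pm e_n\big)+\nabla p+\divv R .
\]
Starting from $p^0:=\sum\lambda_\pm P_\pm$, we define in turn
\begin{align*}
r_1&:=\cM(p^0,R^0)\cdot\nu,& p&:=p^0-\cI r_1,\\
r_2&:=\cM(p,R^0)^\tau,& G&:=-\Xi^{-1}\cI(\Xi r_2),\\
r_3&:=(\divv\nu)\cI r_1+\divv G,& R&:=R^0+G\otimes\nu+\nu\otimes G-(\cI r_3)\nu\otimes\nu,
\end{align*}
and $S:=\sum\rho_\pm\lambda_\pm v_\pm\otimes v_\pm+R$. The fields $\lambda,j_\pm,S,p$ agree on the edges with the pure states of the outer flows.

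\subsection{Equations on the interface}

By \eqref{eq:I} and \eqref{eq:shear},
\begin{align}\begin{split}\label{eq:errors}
\pa_t\lambda_\pm+\divv j_\pm&=t^{\gamma-1}E_\pm\beta,\\
\cM(p,R)&=\big(t^{\gamma-2}E_\nu\,\nu+t^{2\gamma-2}\,\Xi^{-1}E_\tau\big)\beta,
\end{split}\end{align}
where
\[
E_\pm:=t^{1-\gamma}\col{r_\pm},\qquad E_\nu:=t^{2-\gamma}\col{r_1+r_3},\qquad E_\tau:=t^{2-2\gamma}\col{\Xi r_2}.
\]
These are functions of $(t,y)$, and we want them to vanish. The outer flows have zero total flux through the edges. The divergence theorem therefore gives, for every choice of the unknowns,
\begin{equation}\label{eq:mean}
\int_\Gamma(E_++E_-)\,dy=0 .
\end{equation}

We call an expression in the unknowns \emph{regular}, and denote it by $\Reg$, if it is $O_0$ and changes by $O_l$ whenever the unknowns change by $O_l$. The comparison is made at fixed $(t,y,\lambda)$. Regularity is preserved by sums and products, by $t\pa_t$, $t^\gamma\pa_z$ and tangential derivatives, and by $t^{-\gamma}\cI$ and $t^{-\gamma}\col\cdot$. It is also preserved when an expression that vanishes on an edge is divided by the corresponding $\lambda_\pm$.

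To treat $B_\pm$, pull the problem for $\Phi_\pm$ back to $\Omega_\pm$ by a diffeomorphism that depends affinely on the height of the edge. Elliptic regularity then shows that $B_\pm$ is regular. More precisely, adding $t^l(f_l,\psi_{\pm,l})$ to $(f,\psi_\pm)$, with $l\geq1$, changes $B_\pm\cdot\nu$ by
\begin{equation}\label{eq:DN}
t^lN_\pm\psi_{\pm,l}+O_{l+1}.
\end{equation}
Here $N_\pm\psi$ is the derivative along $\nu$ of the harmonic extension of $\psi$ to $\Omega_\pm$, with the Neumann condition on $\pa\Omega$.

\begin{lemma}\label{lem:structure}
The expression $E_\tau$ is regular, and
\begin{align*}
E_\pm&=\pm\big(B_\pm\cdot\nu-(\gamma+t\pa_t)f\big)+t^\gamma\Reg,\\
E_\nu&=-(\gamma-1+t\pa_t)(\rho_+\psi_+-\rho_-\psi_-)-t^{2-\gamma}g[\rho]y_n+t^\gamma\Reg .
\end{align*}
Moreover, $E_\nu=t^{2-\gamma}(P_+-P_-)+t^\gamma\Reg$.
\end{lemma}

\begin{proof}
We have $\jac=1+t^\gamma\Reg$ and $\int_0^1Z=0$. Hence
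\[
\col{\pa_t\lambda}=-\int_0^1\pa_th\,\jac\,d\lambda=-t^{\gamma-1}(\gamma+t\pa_t)f+t^{2\gamma-1}\Reg .
\]
Also $\col{\divv(\lambda_\pm v^0_\pm)}=\pm t^{\gamma-1}B_\pm\cdot\nu+t^{2\gamma-1}\Reg$. This gives the formula for $E_\pm$.

On the edges $\pa_t\Phi_\pm=\pa_t\psi_\pm-\pa_th\,\pa_\nu\Phi_\pm$. Thus \eqref{eq:outer} yields
\begin{equation}\label{eq:P}
t^{2-\gamma}P_\pm=-\rho_\pm\big((\gamma-1+t\pa_t)\psi_\pm+t^{2-\gamma}gy_n\big)+t^\gamma\Reg .
\end{equation}
Since $v_\pm=t^{\gamma-1}\Reg$, we have
\begin{equation}\label{eq:r1}
r_1=(P_+-P_-)\pa_z\lambda+t^{\gamma-2}\Reg .
\end{equation}
It follows successively that $p$, $r_2$ and $r_3$ are of the form $t^{\gamma-2}\Reg$. Integrating across the fan gives the statements on $E_\tau$ and $E_\nu$.
\end{proof}

\subsection{The leading order}

From now on we prescribe
\begin{equation}\label{eq:initial}
f(0)=\frac{A\cdot\nu}\gamma,\qquad\psi_\pm(0)=\Phi^0_\pm|_\Gamma,\qquad\sigma_+(0)=\sigma .
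\end{equation}
Define the relative velocities
\[
U_\pm:=\mp\Big(\frac{\lambda_\mp\,\sigma}{\rho_\pm}+\frac{\gamma c\,m(\lambda)}{\lambda_\pm}\,\nu\Big).
\]
They are smooth on $\Gamma\times[0,1]$, and $\lambda_\pm U_\pm$ vanishes on both edges. Direct computation gives
\begin{equation}\label{eq:U}
\begin{gathered}
\sum\lambda_\pm U_\pm\cdot\nu=0,\qquad \sum\rho_\pm\lambda_\pm U_\pm^\tau=0,\\
\sum\rho_\pm\lambda_\pm(U_\pm\cdot\nu)U^\tau_\pm=\gamma c\,m\,\sigma,\qquad \sum\rho_\pm\lambda_\pm(U_\pm\cdot\nu)^2=\gamma^2c^2m .
\end{gathered}
\end{equation}
Put $\mathcal D_\pm:=\pa_t+v_\pm\cdot\nabla$ and $F_\pm:=\rho_\pm(\mathcal D_\pm v_\pm+ge_n)+\nabla p$. The operators $\mathcal D_\pm$ lower the order by one.

\begin{lemma}\label{lem:leading}
Under \eqref{eq:initial}, the functions $E_\pm,E_\nu,E_\tau$ vanish at $t=0$. Moreover $G=O_{2\gamma-1}$, and
\begin{align}
v_\pm&=t^{\gamma-1}(A_\pm+U_\pm)+O_\gamma,\label{eq:v}\\
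F_\pm&=\rho_\pm\mathcal D_\pm(t^{\gamma-1}U_\pm)+(\pi_\pm+\pa_zp)\nu+O_{\gamma-1}.\label{eq:F}
\end{align}
\end{lemma}

\begin{proof}
Since $B_\pm(0)=A_\pm$, Lemma \ref{lem:structure} gives $E_\pm(0)=E_\nu(0)=0$. Furthermore,
\[
r_\pm=\pm(t^{\gamma-1}A\cdot\nu-\pa_th)\pa_z\lambda+O_0=\pm\gamma ct^{\gamma-1}\pa_z\big(m(\lambda)\big)+O_0 ,
\]
which proves \eqref{eq:v}.

In case (KH) we have $p=O_0$. Thus $\mathcal D_\pm A_\pm$, $ge_n$ and $(\nabla p)^\tau$ are all $O_0$, and \eqref{eq:F} follows. In case (RT), \eqref{eq:P} and \eqref{eq:r1} give $P_\pm=p_0(y)+O_1$ and $p=p_0(y)+O_1$. Then \eqref{eq:F} follows from
\[
\mathcal D_\pm(tA_\pm)=A_\pm+O_2,\qquad \rho_\pm(A_\pm+ge_n)=-\nabla_\Gamma p_0+\pi_\pm\nu .
\]

The errors in the mass equations \eqref{eq:errors} are now $O_0$. Hence
\[
\cM(p,R^0)=\sum\lambda_\pm F_\pm+\divv R^0+O_{\gamma-1}.
\]
For the same reason we may write $\lambda_\pm\mathcal D_\pm(t^{\gamma-1}U_\pm)$ in divergence form, with an error $O_{\gamma-1}$. By \eqref{eq:F} and \eqref{eq:U},
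\[
\sum\lambda_\pm F^\tau_\pm=\pa_z\big(\gamma c\,t^{2\gamma-2}m(\lambda)\sigma\big)+O_{\gamma-1}.
\]
By \eqref{eq:Rhat}, the main term cancels that of $(\divv R^0)^\tau$. Thus $r_2=O_{\gamma-1}$, so $G=O_{2\gamma-1}$ and $E_\tau=O_1$.
\end{proof}

\section{Existence of a subsolution for smooth interfaces}\label{sec:construction}

\subsection{Solving to infinite order}

\begin{proposition}\label{prop:formal}
There are smooth $f,\psi_\pm,\sigma_+$ satisfying \eqref{eq:initial} for which $E_\pm$, $E_\nu$ and $E_\tau$ are negligible. For this choice,
\begin{equation}\label{eq:R}
p=O_0,\qquad\pa_zp=O_{\gamma-2},\qquad R=t^{2\gamma-2}m(\lambda)(\hat R+O_1).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that the four expressions are $O_l$. By Lemma \ref{lem:leading} this holds for $l=1$. Denote their coefficients of $t^l$ by $E_{\pm,l}$, $E_{\nu,l}$ and $E_{\tau,l}$.

We first add $t^l(f_l,\psi_{\pm,l})$ to $(f,\psi_\pm)$. By Lemma \ref{lem:structure} and \eqref{eq:DN}, $E_\pm$ and $E_\nu$ become $O_{l+1}$ provided
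\begin{gather*}
N_+\psi_{+,l}-N_-\psi_{-,l}=-(E_{+,l}+E_{-,l}),\qquad
\rho_+\psi_{+,l}-\rho_-\psi_{-,l}=\frac{E_{\nu,l}}{l+\gamma-1},\\
(l+\gamma)f_l=N_+\psi_{+,l}+E_{+,l}.
\end{gather*}
The first line is a transmission problem for $\divv(\rho_0^{-1}\nabla\,\cdot\,)$, whose unknown is $\rho_\pm$ times the harmonic extension of $\psi_{\pm,l}$. Its only compatibility condition is that the prescribed jump of the flux has mean zero, and this is \eqref{eq:mean}. The Lax--Milgram lemma and elliptic regularity give a smooth solution. The second line then defines $f_l$. Since $E_\tau$ is regular, it is still $O_l$.

Next we add $t^l\sigma_l$ to $\sigma_+$. The scalar expressions $E_\pm,E_\nu$ change by $O_{l+\gamma}$. The tangential part of $\sum\rho_\pm j_\pm$ changes by $-t^{l+\gamma-1}\lambda(1-\lambda)\sigma_l$. The pressure and the flux $\sum\rho_\pm v_\pm\otimes j_\pm$ change by $O_{l+2\gamma-2}$, and do not change on the edges. By \eqref{eq:columns} and $\Xi=\Id+O_\gamma$, the change in $E_\tau$ is
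\[
-(l+2\gamma-1)\,cJ_1\sigma_l\,t^l+O_{l+1}.
\]
A suitable $\sigma_l$ therefore makes $E_\tau=O_{l+1}$.

By induction we obtain formal power series for the unknowns. Borel's lemma provides smooth functions with these Taylor series. The four expressions are regular, so they are negligible for these functions.

The last statement of Lemma \ref{lem:structure} now gives $P_+-P_-=O_{2\gamma-2}$. Hence $r_1=O_{\gamma-2}$ by \eqref{eq:r1}, which proves the bounds on $p$. It also gives $r_3=O_{2\gamma-2}$. Thus $G$ and $\cI r_3$ are $O_{2\gamma-1}$. Both vanish on the edges, where $m$ has simple zeros, and the formula for $R$ follows.
\end{proof}

\subsection{Removing the remainder}

An error in the momentum equation can be absorbed by a compactly supported stress only if its total force and torque vanish. We avoid these conditions by also correcting the density and integrating forward in time.

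\begin{lemma}\label{lem:correction}
One can add to $(\lambda,j_+,j_-,S)$ negligible fields supported in the core so that the mass and momentum equations in \eqref{eq:linear} hold exactly.
\end{lemma}

\begin{proof}
By \eqref{eq:mean} and the connectedness of $\Gamma$, there is a negligible solution $\phi$ of $\Delta_\Gamma\phi=t^{\gamma-1}(E_++E_-)$. Subtract $\cT\nabla_\Gamma\phi$ from $j_-$. By \eqref{eq:piola}, the errors in the two mass equations become opposite; call them $\pm\zeta$. Call the error in the momentum equation $r$. Both $\zeta$ and $r$ are negligible and supported in the core. It remains to find a correction $(\theta',j',-j',S')$ with
\[
\pa_t\theta'+\divv j'=-\zeta,\qquad [\rho](\pa_tj'+g\theta'e_n)+\divv S'=-r .
\]

Suppose first that $[\rho]>0$. Let $V:=(\pa_th)\nu$ be the velocity of the level sets, and put $LY:=\pa_tY+\pa_k(V_kY)$. In the coordinates $(t,y,\lambda)$, the equation $LY=Y_1$ reads
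\[
\pa_t(\jac\,\pa_\lambda h\,Y)=\jac\,\pa_\lambda h\,Y_1 .
\]
Integration from $t=0$ therefore inverts $L$ on negligible functions supported in the core. Define successively a scalar $\alpha$, a vector $b$, a matrix $\Theta$ and a skew matrix $N$ by
\begin{gather*}
L\alpha=-\zeta,\qquad L^2b=\pa_t(\alpha V)+g\alpha e_n+r/[\rho],\\
\Theta:=\pa_t(b\otimes V)+Lb\otimes V+g\,e_n\otimes b,\qquad LN=-\Theta^{\rm skew}.
\end{gather*}
Set $\theta':=\alpha+\divv b$ and $j':=\alpha V-\pa_tb+\divv N$. The mass equation holds because $\divv\divv N=0$. Moreover,
\[
\pa_tj'+g\theta'e_n+r/[\rho]=\divv(\Theta+\pa_tN)=\divv\big(\Theta^{\rm sym}-\pa_k(V_kN)\big).
\]
As in Belinfante's symmetrization of stress tensors, $\pa_k(V_kN)$ has the same divergence as the symmetric matrix $\Theta'_{ij}:=\pa_k(V_jN_{ik}+V_iN_{jk})$. Hence we may take $S':=[\rho](\Theta'-\Theta^{\rm sym})$.

Suppose now that $[\rho]=0$. The mass equations are corrected by $\theta'=\alpha$ and $j'=\alpha V$. To correct the momentum equation, we add to $j_-$ a divergence-free field $v'$ with $\rho_-\pa_tv'+\divv S'=-r$.

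We first show that $\int r\,dx=0$. Let $\bar v$ be the continuous divergence-free field which equals $j_++j_-$ in the fan and the outer flow elsewhere. Then
\[
r=\rho_-\pa_t\bar v+\divv S+\nabla(p+g\rho_-x_n)\quad\text{in }\Omega .
\]
If $\Omega$ is the channel, the horizontal components of $\int r$ are those of $\rho_-\frac{d}{dt}\int\bar v$. In general, $\int r$ also contains the force on the walls. Neither need vanish at this stage, so a preliminary correction is required.

For this purpose we change $\psi_+$ by a negligible function of $t$ alone, and we add to $j_-$ a divergence-free field supported in the core. These operations change $\int r$ by negligible multiples of $\int_\Gamma\nu$ and of the vectors $\int_\Gamma Y$ with $\divv_\Gamma Y=0$. They do not span $\R^n$ for every $\Gamma$. The argument thus covers equal densities only for some interfaces; see Remark \ref{rem:equal} for the precise restriction.
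\end{proof}

\begin{remark}[Restriction for equal densities]\label{rem:equal}
When $\rho_+=\rho_-$, we claim Lemma \ref{lem:correction}, Theorem \ref{thm:main}, and the assertion in part c) of the remark following Theorem \ref{thm:upper} \emph{only if $\Omega$ is the channel and $\Gamma$ separates its two walls}. For $\rho_+>\rho_-$, and hence throughout case (RT), there is no restriction.

Here are the details in that setting. Add a negligible constant $\varpi(t)$ to the pressure in $\Omega_+(t)$, and add $\varpi(t)\chi(\lambda)$ to it in the fan. This changes $r$ by a negligible field supported in the core, whose integral is $\pm\varpi|\T^{n-1}|e_n$. We choose $\varpi$ so that $\int r_n=0$.

The projection $\Gamma\to\T^{n-1}$ has degree $\pm1$, so the forms $dx_1,\dots,dx_{n-1}$ are independent in $H^1(\Gamma;\R)$. By Hodge theory there are tangent fields $Y_i$ with $\divv_\Gamma Y_i=0$ and $\int_\Gamma Y_i\cdot e_k=\delta_{ik}$ for $i,k<n$. The fields $\cT Y_i$ are divergence-free, and
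\[
\int\cT Y_i\,dx=\int_0^1\chi'\int_\Gamma Y_i\cdot\nabla_\Gamma(y+h\nu)\,dy\,d\lambda=\int_\Gamma Y_i .
\]
The vertical component of this vector is zero. Adding to $j_-$ the fields $\cT Y_i$, with coefficients $-\rho_-^{-1}\int_0^t\int r_i$, therefore gives $\int r=0$.

By \eqref{eq:I} and \eqref{eq:piola}, applied to each component, we can now write $r=\divv\Theta$. The matrix $\Theta$ is negligible and supported in the core. Define $N$ and $\Theta'$ from $\Theta$ as in the proof above. Then $v':=\rho_-^{-1}\divv N$ and $S':=\Theta'-\Theta^{\rm sym}$ complete the correction.
\end{remark}

Denote the corrected volume fraction by $\bar\theta$, and keep the notation $j_\pm,S$ for the corrected fields. We redefine
\[
v_\pm:=j_\pm/\bar\theta_\pm,\qquad R:=S-\sum\rho_\pm\bar\theta_\pm v_\pm\otimes v_\pm .
\]
These changes are negligible and supported in the core. Thus \eqref{eq:v}, \eqref{eq:F} and \eqref{eq:R} remain valid for small $T$.

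\subsection{The energy balance}

Put
\[
q^0:=\sum\big(\tfrac12\rho_\pm|v_\pm|^2+p\big)j_\pm,\qquad
\mathfrak e:=-\big(\tfrac12\pa_t\tr S+\divv q^0+gu_n\big).
\]

\begin{lemma}\label{lem:energy}
We have $\mathfrak e=O_{2\gamma-3}$ and $\col{\mathfrak e}=t^{3\gamma-3}(D_\kappa+O_1)$, where $D_\kappa$ is smooth on $\Gamma$ and $|D_\kappa-D|\leq C\kappa$.
\end{lemma}

\begin{proof}
The mass and momentum equations give
\[
\mathfrak e=-\sum\bar\theta_\pm F_\pm\cdot v_\pm-\tfrac12\pa_t\tr R,\qquad\sum\bar\theta_\pm F_\pm=-\divv R .
\]
Since $F_\pm=O_{\gamma-2}$, the first claim follows.

In the rest of the proof, $\simeq$ denotes equality up to $O_{3\gamma-2}$. By \eqref{eq:columns}, $t^{\gamma-1}A_-\cdot\col{\divv R}\simeq0$. We may therefore subtract $t^{\gamma-1}A_-$ from both velocities. With \eqref{eq:v} this gives
\begin{equation}\label{eq:split}
\col{\mathfrak e}\simeq-t^{\gamma-1}s\cdot\col{\lambda F_+}-\sum\col{\lambda_\pm F_\pm\cdot t^{\gamma-1}U_\pm}-\tfrac12\pa_t\col{\tr R}.
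\end{equation}
If $Y=O_k$ and $\lambda_\pm Y$ vanishes on the edges, then the mass equation and \eqref{eq:columns} yield
\[
\col{\lambda_\pm\mathcal D_\pm Y}=\pa_t\col{\lambda_\pm Y}+O_{k+2\gamma-1}.
\]
We combine this with \eqref{eq:F} and $\jac\,dz=t^\gamma(cZ'+O_\gamma)\,d\lambda$.

Since $s$ is tangential, the first term of \eqref{eq:split} satisfies
\[
-t^{\gamma-1}s\cdot\col{\lambda F_+}\simeq t^{\gamma-1}s\cdot\pa_t\big(t^{2\gamma-1}cJ_1\sigma\big)=(2\gamma-1)t^{3\gamma-3}J_1c\,s\cdot\sigma .
\]
In the second term $\pa_zp$ drops out by \eqref{eq:U}, and
\begin{align*}
\sum\col{\lambda_\pm F_\pm\cdot t^{\gamma-1}U_\pm}
&\simeq\pa_t\Big\langle\tfrac12t^{2\gamma-2}\sum\rho_\pm\lambda_\pm|U_\pm|^2\Big\rangle-\gamma ca\,t^{\gamma-1}\col m\\
&\simeq t^{3\gamma-3}\Big((3\gamma-2)\big(J_2c|\sigma|^2+\tfrac12\gamma^2Ic^3\big)-\gamma Ic^2a\Big).
\end{align*}
Here we used $at^{2\gamma-1}=at^{3\gamma-3}$, which holds because $a=0$ when $\gamma=1$. Finally,
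\[
\tfrac12\pa_t\col{\tr R}\simeq\tfrac12(3\gamma-2)t^{3\gamma-3}Ic\tr\hat R .
\]
Inserting \eqref{eq:Rhat} and comparing with \eqref{eq:D} completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For equal densities we work in the setting of Remark \ref{rem:equal}. Choose first $\kappa$ and then $T$ small. By Lemma \ref{lem:energy}, $t^{3-3\gamma}\int_\Gamma\col{\mathfrak e}$ is then positive and within $\varepsilon$ of $\int_\Gamma D$. If $D>0$, we also have $\col{\mathfrak e}>0$. In the fan set
\[
q':=(\cI\mathfrak e)\nu,\qquad q:=q^0+q',\qquad d:=\col{\mathfrak e}\beta .
\]
By \eqref{eq:I}, the last equation of \eqref{eq:linear} holds. Extend $\bar w:=(\bar\theta,j_+,j_-,S,q)$ and $p$ by the outer flows, and extend $d$ by zero. All these fields are continuous across the edges, so \eqref{eq:linear} holds in $(0,T)\times\Omega$.

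We apply Lemma \ref{lem:hull} with $\mu:=\frac\kappa2t^{2\gamma-2}m(\lambda)$. By \eqref{eq:R}, we have $\mu\Id<R<L\mu\Id$ in $\sU_t$ for a fixed $L$. Since $q'=O_{3\gamma-3}$ vanishes on the edges, $|q'|\leq Ct^{\gamma-1}\mu$. Hence $\bar w$ is a subsolution with mixing zone $\bigcup_t\{t\}\times\sU_t$ and $M(t)=Ct^{\gamma-1}$.

For the last assertion of the theorem, let $\bar{\mathfrak e}(t)>0$ be the mean of $\col{\mathfrak e}$ over $\Gamma$, and let $\phi$ be the mean-zero solution of $\Delta_\Gamma\phi=\col{\mathfrak e}-\bar{\mathfrak e}$. Take instead
\[
q':=(\cI\mathfrak e)\nu+\cT\nabla_\Gamma\phi,\qquad d:=\bar{\mathfrak e}\beta\geq0 .
\]
By \eqref{eq:piola}, the energy equation still holds. The new flux is $O_{2\gamma-3}$ and supported in the core, so $|q'|\leq C\mu/t$. We obtain a subsolution with $M(t)=C/t$.

In either case, Theorem \ref{thm:CI} provides infinitely many pairs $(\theta,v)$, with $v=j_++j_-$, which solve \eqref{eq:euler} and \eqref{eq:balance} for $t>0$ and satisfy (i)--(iii). Near $\pa\Omega$ they are classical and satisfy the boundary condition.

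It remains to consider $t=0$. By Theorem \ref{thm:CI}(c) and $|\sU_t|\leq Ct^\gamma$,
\[
\int_{\sU_t}|v|^2\,dx\leq Ct^\gamma\quad\text{for almost every }t .
\]
Thus $(\theta,v)(t)\to(\theta_0,v_0)$ in $L^2$ as $t\to0$ outside a null set. Together with $|v|\leq C/t$, the same estimate gives $v\in L^\infty(0,T;L^3)$. Therefore the initial conditions in Definition \ref{def:solution} and in \eqref{eq:balance} hold. This proves (iv), and admissibility follows from $\int d\,dx>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Take $\sigma:=J_1s/(4J_2)$ and $c$ constant. Young's inequality, applied to the last term of \eqref{eq:D}, gives constants $c_0,C>0$ independent of $c$ such that
\[
D\geq c_0c|s|^2+\gamma Ic^2a-Cc^3 .
\]
If $s\not\equiv0$, then $\int_\Gamma D>0$ for small $c$. If $a>0$ on $\{s=0\}$, then by compactness $D>0$ for small $c$.

There remains case (RT) with $s\equiv0$. Since $s=(\rho_-^{-1}-\rho_+^{-1})\nabla_\Gamma p_0$, we can normalize $p_0=0$ on $\Gamma$. Then $A$ is the gradient of the Lipschitz function $-p_0/\rho_0-gx_n$. It is also divergence-free and tangent to $\pa\Omega$, so $A=0$. Hence $x_n$ has a constant value $z_0$ on $\Gamma$.

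If the heavy fluid is on top, then $a=g[\rho]>0$ and the first paragraph applies. If it is below, conservation of mass and admissibility give
\[
\frac12\int\rho|v|^2+g[\rho]\int|\theta-\theta_0|\,|x_n-z_0|\leq0 .
\]
Thus $v=0$ and $\theta=\theta_0$.
\end{proof}

\subsection{The upper bound}

We use the relative energy method, with a comparison field that is smoothed at the scale of the mixing zone.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
The energy is bounded, so only small times matter. Fix a small $t_*>0$ and put $\ell:=t_*^\gamma$.

Define $A_\ell$ as the convolution of $A$ with a radial mollifier of radius $\ell$ in a fixed neighbourhood of $\Gamma$, and as $A$ elsewhere. The components of $A$ are harmonic away from $\Gamma$. Hence $A_\ell=A$ outside the layer $\Gamma_\ell:=\{\dist(\cdot,\Gamma)\leq\ell\}$. In particular, $A_\ell$ is smooth, bounded, divergence-free and tangent to $\pa\Omega$.

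For $t\leq t_*$ put $W:=t^{\gamma-1}A_\ell$, so that $|\nabla W|\leq C/t_*$. Let
\[
\cK(t):=\frac12\int\rho|v-W|^2,\qquad Q(t):=\int_{\{\theta\neq\theta_0\}}\dist(x,\Gamma)\,dx .
\]
Splitting at distance $\sqrt Q$ from $\Gamma$ shows that $|\{\theta\neq\theta_0\}|\leq C\sqrt Q$. Since $Q$ is the integral of $\theta_0-\theta$ against the signed distance, we can test the equations for $\theta$ and $1-\theta$ with the negative and positive parts of that distance. This gives
\begin{equation}\label{eq:Q}
Q(t)\leq\int_0^t\!\int_{\{\theta\neq\theta_0\}}|v|\leq C\int_0^t\big(Q^{1/4}\cK^{1/2}+t_*^{\gamma-1}Q^{1/2}\big).
\end{equation}

Next we test the momentum equation with $W$, and the mass equation with $\frac12|W|^2$ and $gx_n$. Together with admissibility this yields
\begin{equation}\label{eq:K}
\cK(t)\leq\cK(0)-\int_0^t\!\int\rho(v-W)\cdot\big(\pa_tW+v\cdot\nabla W+ge_n\big),
\end{equation}
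where $\cK(0)\leq Ct_*^{3\gamma-2}$. The part of the integrand containing $(v-W)\cdot\nabla W$ contributes at most $C\cK/t_*$.

In case (KH), the remaining force $\rho(\pa_tW+W\cdot\nabla W+ge_n)$ has $L^2$ norm at most $Ct_*^{-1/2}$. In case (RT) it equals
\[
-\nabla p_0+O\big(\mathbf 1_{\Gamma_\ell}+\mathbf 1_{\{\theta\neq\theta_0\}}+t_*^2\big).
\]
The gradient is orthogonal to $v-W$, and the rest has $L^2$ norm at most $C(t_*+Q^{1/4})$.

Set $Y:=1+t_*^{2-3\gamma}\cK+t_*^{-2\gamma}Q$. In both cases, \eqref{eq:Q} and \eqref{eq:K} now give
\[
Y(t)\leq C+\frac C{t_*}\int_0^tY\qquad\text{for almost every }t\leq t_* .
\]
By Gronwall's lemma $Y\leq C$, with $C$ independent of $t_*$. Using this on $[t_*/2,t_*]$ for dyadic $t_*$ proves both estimates.
\end{proof}

\appendix

\section{Convex integration}\label{sec:CI}

A \emph{perturbation} is a field $w'=(\theta',j'_+,j'_-,S',q')\in C_c^\infty(\sU)$ which solves
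\begin{gather*}
\pm\pa_t\theta'+\divv j'_\pm=0,\qquad\pa_tu'+\divv S'+g[\rho]\theta'e_n=0,\\
\tfrac12\pa_t\tr S'+\divv q'+gu_n'=0 .
\end{gather*}

\begin{lemma}\label{lem:waves}
Let $\hat w$ be the difference of two pure states with the same pressure, and let $\eta\in C_c^\infty(\sU)$. There are $\xi_0\in\R$, a unit vector $\xi$, and perturbations $w'_N$ supported in the support of $\eta$, such that
\[
w'_N=\hat w\,\eta\sin\big(N(\xi_0t+\xi\cdot x)\big)+O(1/N)
\]
uniformly. In the channel we assume that $\eta$ is supported in a coordinate ball.
\end{lemma}

\begin{proof}
Let $v_1,v_2$ be the two velocities. Choose $\xi\perp v_1-v_2$ and $\xi_0:=-\xi\cdot v_1$. Then plane waves with amplitude $\hat w$ and direction $(\xi_0,\xi)$ solve the principal part of the system.

Say that a function has size $N^k$ if its derivatives of order $i$ are $O(N^{k+i})$ for every $i$. We start with
\[
\hat w\,\Delta^3\big(-N^{-6}\eta\sin(N(\xi_0t+\xi\cdot x))\big).
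\]
The error in each equation is $\Delta^3$ applied to a function of size $N^{-6}$.

An error $\Delta^3r$ in a mass equation is removed by subtracting $\nabla\Delta^2r$ from the corresponding flux. The error in the momentum equation is then $\Delta^2r'$, with $r'$ of size $N^{-4}$. It is removed by subtracting
\[
\Delta\big(\nabla r'+(\nabla r')^T-(\divv r')\Id\big)
\]
from $S'$. The error in the energy equation is then $\Delta r''$, with $r''$ of size $N^{-2}$. It is removed by subtracting $\nabla r''$ from $q'$. All the corrections have size $N^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CI}]
Write $K_{t,x}:=K(p(t,x),M(t))$. These compact sets vary continuously, so the condition $w\in\operatorname{int}\conv K_{t,x}$ is open in $(t,x,w)$.

Let $\mathscr X_0$ consist of the sums $\bar w+w'$, with $w'$ a perturbation, which satisfy this condition on $\sU$ and satisfy (b) with strict inequality. This set is bounded in $L^2(\sU)$ with the weight $(1+M)^{-6}$; we denote the weighted norm by $\|\cdot\|$. Its weak closure $\mathscr X$ is a compact metrizable space of solutions of \eqref{eq:linear}.

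Weak convergence in $\mathscr X$ implies weak convergence of $\theta(t)$, locally uniformly in $t\in(0,T)$, by the mass equation. Hence (b) holds on $\mathscr X$. For a perturbation,
\[
\int u'_n=[\rho]\int j'_{+,n}=[\rho]\frac d{dt}\int\theta'x_n ,
\]
because $j'_++j'_-$ is divergence-free. Integrating the energy equation therefore gives (c) on $\mathscr X_0$, and hence on $\mathscr X$.

Let $w$ be an interior point of $\conv K_{t,x}$. By Carath\'eodory's theorem, $w=\sum_i\alpha_iw_i$ is a convex combination of a bounded number of points of $K_{t,x}$. Let $\alpha_1$ be the largest weight. For some $i$, the vector $\hat w:=\frac12\alpha_i(w_i-w_1)$ satisfies $|\hat w|\geq c_n\dist(w,K_{t,x})$. Since $w\pm2\hat w$ belong to the hull, the segment $w+[-1,1]\hat w$ lies in its interior.

Now let $w\in\mathscr X_0$. Cover most of $\sU$ by finitely many small disjoint balls, and apply Lemma \ref{lem:waves} in each, with the amplitude chosen at its centre. This yields $w_N\in\mathscr X_0$ with
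\begin{equation}\label{eq:gain}
w_N\rightharpoonup w,\qquad\liminf_{N\to\infty}\|w_N-w\|\geq c_n'\|\dist(w,K_{t,x})\| .
\end{equation}
The strict form of (b) is preserved because the waves oscillate in space, and so tend to zero weakly, uniformly in time.

The norm is a function of the first Baire class on $\mathscr X$. Its points of continuity therefore form a residual set. Every sequence in $\mathscr X_0$ converging weakly to such a point converges strongly. By \eqref{eq:gain} and a diagonal argument, such a point takes values in $K_{t,x}$ almost everywhere.

Finally, let $[t_1,t_2]\times\overline B\subset\sU$ be a cylinder with rational data. The condition $0<\int_B\theta(t)<|B|$ on $[t_1,t_2]$ is open in $\mathscr X$ and holds on the dense subset $\mathscr X_0$. Hence (a) holds on a residual set as well; compare \cite{CFM1}. The intersection of the two residual sets accumulates at $\bar w$ and does not contain it, so it is infinite.
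\end{proof}

\end{document}
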